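\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\newcommand{\cH}{\mathcal H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[Isoperimetric Inequalities for General Varifolds]{Isoperimetric
Inequalities for General Varifolds via Conformal Reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An isoperimetric inequality is proved for arbitrary varifolds in Euclidean
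space, with a covering by balls in place of a lower bound on the density.
The constant is independent of the codimension, exceeds that of the round
ball by a factor less than $\sqrt e$, and is sharp in dimension two.  The
best constant in the inequality of Menne and Scharrer for diffused surfaces
is thereby determined to within a factor of five in every dimension, and it
is shown to differ from the constant of the ball in dimensions seven and
higher.  An inequality for surfaces is also obtained which contains both
Willmore's inequality and the sharp isoperimetric inequality for minimal
surfaces.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The isoperimetric inequality of Allard \cite{All} and Michael--Simon
\cite{MSi} bounds the volume of a compact submanifold $\Si^k\subset\R^n$ in
terms of $|\pa\Si|+\int_\Si|H|\,da$.  Its constant can be taken independent
of $n$.  In this paper we prove a form of this inequality which applies to
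every $k$-varifold $V$, rectifiable or not, and whose constant is within a
universal factor of the best possible one.  We write $\|V\|$ for the weight
measure of $V$ and $|\de V|$ for the total mass of its first variation, and
we assume throughout that $\|V\|(\R^n)$ and $|\de V|$ are finite.  Set
$$
c_j=e^{\frac12-\frac1j},
$$
so that $c_2=1$ and $c_j<\sqrt e$ for all $j$.

\begin{theorem}\label{cover}
Let $2\le j\le k\le n$ be integers and let $V$ be a $k$-varifold in $\R^n$.
If a Borel set $E$ is covered by countably many open balls of radii $r_i$
with $\sum r_i^j<\infty$, then
\begin{equation}\label{coverineq}
k\,\|V\|(E)\le c_j\Big(\sum_i r_i^j\Big)^{1/j}|\de V|.
\end{equation}
\end{theorem}

For a single ball of radius $r$, the bound $k\|V\|(E)\le r|\de V|$ is an
elementary consequence of the first variation formula (compare \cite{MSp}),
and summing it gives the factor $\sum r_i$.  The point of
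Theorem~\ref{cover} is that the radii may be summed in $\ell^j$ instead.
One cannot take $j>k$, since a $k$-dimensional disk has coverings with
$\sum r_i^j$ arbitrarily small.  For $j=2$ the inequality is sharp for all
$k$ and $n$: equality holds for every free boundary minimal submanifold of
a ball, covered by that ball.

Our main application concerns diffused surfaces, for which the density may
vanish everywhere.  Let $\om_k$ be the volume of the unit ball in $\R^k$ and
consider the maximal function
$$
M(x)=\sup\Big\{\frac{\|V\|(B(y,r))}{\om_kr^k}: x\in B(y,r)\Big\}.
$$
Menne and Scharrer \cite{MSc} proved that
\begin{equation}\label{MS}
\|V\|\big(\{M\ge d\}\big)^{1-1/k}\le \ga(k)\,d^{-1/k}\,|\de V|,
\qquad d>0.
\end{equation}
Here $\ga(k)$ denotes the least constant for which this holds for all $n$
and $V$.  The round disk shows that $\ga(k)\ge(k\om_k^{1/k})^{-1}$.  The
value of $\ga(k)$ for $k\geq 2$ is left open in \cite{MSc}, and the upper
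bound obtained there exceeds this lower bound by a factor exponential in
$k$.  We determine the order of magnitude of $\ga(k)$, and we also show that
the disk is not extremal in general.

\begin{theorem}\label{gamma}
For every $k\ge2$,
$$
1\le k\om_k^{1/k}\ga(k)\le 3c_k<5.
$$
The first inequality is strict if $k\ge7$, and
$\liminf_{k\to\infty}k\om_k^{1/k}\ga(k)\ge2$.
\end{theorem}

\noindent
In particular, $\ga(k)$ is bounded above and below by universal multiples of
$k^{-1/2}$.

Much more is known for smooth submanifolds, where the constant is expected
to be that of the ball.  This goes back to Carleman \cite{C} for minimal
disks.  It was proved by Almgren \cite{Alm} for area minimizers and by
Brendle \cite{B} for arbitrary submanifolds of codimension at most two; an
extension to codimension four due to Han and Xu is described in \cite{LWZ}.
Brendle's method applies in any codimension, but its constant degenerates as
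$n\to\infty$.  It has been extended to classes of rectifiable varifolds by
Tsiamis \cite{Ts} and Santilli \cite{S}.  For $L^p$ Sobolev inequalities with
$p>1$ and constants independent of the codimension, see \cite{BKM},
\cite{CM}, \cite{XZ}.

The work closest to ours is the recent paper \cite{LWZ} of Li, Wu and Zhou.
They prove that a compact surface of area $A$ and boundary length $L$ in any
$\R^n$ satisfies
\begin{equation}\label{LWZ}
\sqrt{4\pi A}\le L+\int_\Si|H|\,da,
\end{equation}
using winding numbers of random planar projections.  The case $j=k=2$ of
Theorem~\ref{cover} contains \eqref{LWZ}.  It is stronger even for smooth
surfaces, since $\pi\sum r_i^2$ can be much smaller than the area.  In
dimension two our method also gives an estimate in terms of the Willmore
energy $W=\frac14\int_\Si|H|^2\,da$.

\begin{theorem}\label{willmore}
Every compact immersed surface in $\R^n$, with or without boundary,
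satisfies
\begin{equation}\label{willmoreineq}
\Big(\frac{L^2}{4\pi A}\Big)^{1/3}+\Big(\frac{W}{4\pi}\Big)^{1/2}\ge1.
\end{equation}
\end{theorem}

\noindent
Equality holds for flat round disks and for round spheres.  For closed
surfaces \eqref{willmoreineq} is Willmore's inequality $W\ge4\pi$.  It gives
a positive lower bound for $L^2/A$ whenever $W<4\pi$, and large spherical
caps show that this range is optimal.  By comparison, \eqref{LWZ} and the
Cauchy--Schwarz inequality give such a bound only for $W<\pi$.

We have not obtained sharp constants in all cases.  We do not know whether
$c_j$ can be replaced by $1$ when $j\ge3$.  For $j=k$ this would imply the
sharp isoperimetric inequality for minimal submanifolds of every dimension
and codimension, which we do not prove here.  Nor do we determine the exact
value of $\ga(k)$.

To prove Theorem~\ref{cover} we construct a function with bounded gradient
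whose Hessian has large trace on every $j$-plane over $E$.  The natural
candidate is a Riesz potential.  Such potentials underlie the monotonicity
formula and Simon's proof that $2\pi A\le L^2$ for minimal surfaces (see
\cite{To}), and the logarithmic one is used in \cite{LWZ}.  In the plane,
the gradient of the potential of a set is controlled by the sharp estimate
of Ahlfors and Beurling \cite{AB}.  In higher codimension no such estimate
holds, because the set can accumulate in a small region.  We repair this by
reflecting the potential in all spheres of a fixed radius, adding a
quadratic to each reflection, and taking the upper envelope.  Conformal
invariance gives the bound for the Hessian.  The envelope is also a
sup-convolution, and this gives the bound for the gradient.  Comparison with
Kelvin transforms is the basis of the method of moving spheres, used for the
operator \eqref{S} in \cite{LL}.  Sup-convolution is a standard device in the
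theory of viscosity solutions (\cite{CIL}), and functions whose Hessian has
nonnegative trace on all $j$-planes are studied in \cite{HL}.

The plan of the paper is the following.  After fixing notation in
\S\ref{notation}, we introduce in \S\ref{reflection} a conformally invariant
class of functions and establish the properties of the envelope.  In
\S\ref{potentials}, we associate a function in this class to any finite
family of balls and prove Theorem~\ref{cover}.  We prove
Theorem~\ref{gamma} in \S\ref{diffused} and Theorem~\ref{willmore} in
\S\ref{two}.

\section{Notation and Conventions}\label{notation}

$B(y,r)$ is the open ball in $\R^n$ with center $y$ and radius $r$.  A linear
subspace $P\subset\R^n$ is identified with the orthogonal projection onto it,
and $P^\perp=I-P$.  For a matrix $T$ we set $\tr_PT=\tr(PT)$, and for a vector
field $X$ we set $\dv_PX=\tr_PDX$.  The symbols $\na$ and $D^2$ always denote
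the gradient and Hessian on $\R^n$.

A $k$-varifold $V$ is a Radon measure on the product of $\R^n$ with the
Grassmannian of $k$-planes, and $\|V\|$ is its projection to $\R^n$.  We set
$$
|\de V|=\sup\Big\{\int\dv_QX(x)\,dV(x,Q):
X\in C^1_c(\R^n,\R^n),\ |X|\le1\Big\}.
$$
Compact manifolds are smooth and nonempty.  They may have boundary and need
not be connected or orientable.  For an immersion $f:\Si^k\to\R^n$, the mean
curvature vector $H$ is the trace of the second fundamental form and $\nu$ is
the outward unit conormal.  Thus
\begin{equation}\label{firstvar}
\int_\Si\dv_{T\Si}X\,da=\int_{\pa\Si}\langle X,\nu\rangle
-\int_\Si\langle X,H\rangle\,da,
\end{equation}
and the associated varifold satisfies $|\de V|\le|\pa\Si|+\int_\Si|H|\,da$.

A function $U$ is locally semiconvex if on each ball $U+C|x|^2$ is convex for
some $C$.  We use the following standard facts (\cite[\S\S6.3, 6.4]{EG}).  The
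distributional Hessian of such a function is a matrix-valued Radon measure
with nonnegative singular part.  At almost every point $U$ has a second order
Taylor expansion, whose Hessian $D^2U$ is the density of the absolutely
continuous part of this measure.  A subscript $\eta$ will denote convolution
with a smooth nonnegative mollifier supported in $B(0,\eta)$.  It follows that
for each fixed subspace $P$,
\begin{equation}\label{mollify}
\tr_PD^2(U_\eta)\ge(\tr_PD^2U)_\eta\qquad\text{everywhere on }\R^n.
\end{equation}

\section{Reflection}\label{reflection}

Fix an integer $j$ with $2\le j\le n$.  For a smooth function $u$, set
\begin{equation}\label{S}
S[u]=D^2u+2\,\na u\otimes\na u-|\na u|^2I.
\end{equation}
When $n\ge3$ this is half the Schouten tensor of the metric $e^{-4u}|dx|^2$.
If $P$ is a $j$-plane, then
\begin{equation}\label{traces}
\tr_PD^2u=\tr_PS[u]+(j-2)|P\na u|^2+j|P^\perp\na u|^2\ge\tr_PS[u].
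\end{equation}
We say that $u\in C^\infty(\R^n)$ is {\it $j$-admissible} if it has the
following two properties:
\begin{enumerate}
\item[(i)] $\tr_PS[u]\ge0$ at every point, for every $j$-plane $P$.
\item[(ii)] For large $|y|$ we have $u(y)=\log|y|+\varphi(y/|y|^2)$, where
$\varphi$ is smooth near the origin and $\varphi(0)=0$.
\end{enumerate}
The reflection of $u$ in the unit sphere centered at $p$ is the function
$$
u^p(x)=u\Big(p+\frac{x-p}{|x-p|^2}\Big)+\log|x-p|,\qquad x\ne p.
$$
It agrees with $u$ on that sphere.

\begin{lemma}\label{kelvin}
If $u$ is $j$-admissible, then $u^p(x)$ extends to a smooth function of
$(p,x)\in\R^n\times\R^n$ with $u^p(p)=0$.  Moreover, $\tr_PD^2u^p\ge0$ on
$\R^n$ for every $p$ and every $j$-plane $P$.
\end{lemma}
\begin{proof}
Set $v=x-p$, $y=p+v/|v|^2$ and $b=1+2\langle p,v\rangle+|p|^2|v|^2$.  Then
$|y|^2|v|^2=b$, so for small $v\neq 0$, locally uniformly in $p$,
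$$
u^p(x)=\tfrac12\log b+\varphi\Big(\frac{v+|v|^2p}{b}\Big).
$$
This proves the first statement.

The second rests on the conformal invariance of $S$, which we verify
directly.  The computation is invariant under translations, so take $p=0$.
Set $\rho=e^{2u}$ and $\widetilde\rho=e^{2u^0}$.  Then
$\widetilde\rho(x)=|x|^2\rho(y)$ with $y=x/|x|^2$, and
$$
2\rho\,S[u]=D^2\rho-\frac{|\na\rho|^2}{2\rho}I.
$$
The differential of $x\mapsto y$ is $|x|^{-2}O$, where
$O=I-2|x|^{-2}x\otimes x$ is orthogonal and symmetric.  With $\rho$ and its
derivatives evaluated at $y$, we have
$\na\widetilde\rho=2\rho x+O\na\rho$.  Hence
\[
\begin{split}
D^2\widetilde\rho&=|x|^{-2}O(D^2\rho)O
+2\big(\rho-|x|^{-2}\langle x,\na\rho\rangle\big)I,\\
\frac{|\na\widetilde\rho|^2}{2\widetilde\rho}
&=|x|^{-2}\frac{|\na\rho|^2}{2\rho}
+2\big(\rho-|x|^{-2}\langle x,\na\rho\rangle\big).
\end{split}
\]
Subtracting gives $S[u^0](x)=|x|^{-4}O\,S[u](y)\,O$.  Since $O$ takes
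$j$-planes to $j$-planes, (i) and \eqref{traces} show that
$\tr_PD^2u^0\ge0$ for $x\ne0$.  This holds also at $x=0$ by continuity.
\end{proof}

We define the {\it envelope} of a $j$-admissible function $u$ by
\begin{equation}\label{U}
U(x)=\max_{|p-x|\le1}\Big[u^p(x)+\tfrac12\big(|x-p|^2-1\big)\Big].
\end{equation}

\begin{proposition}\label{envelope}
The envelope $U$ is locally semiconvex and has Lipschitz constant at most
$1$.  At almost every $x\in\R^n$, one of the following holds:
\begin{enumerate}
\item[(a)] $\tr_PD^2U(x)\ge j$ for every $j$-plane $P$.
\item[(b)] $u(x)\ge-\frac12$, $\na U(x)=\na u(x)$, and
$D^2U(x)\ge D^2u(x)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $F(x,v)$ be the expression in brackets in \eqref{U} with $p=x-v$.  By
Lemma~\ref{kelvin}, $F$ is smooth.  So on any ball the Hessians of the
functions $F(\cdot,v)$, $|v|\le1$, are uniformly bounded, and their maximum
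$U$ is locally semiconvex.

Define $\psi:[0,\infty)\to\R$ by
$$
\psi(a^{-1}-a)=-\log a+\tfrac12(1-a^2),\qquad 0<a\le1.
$$
Differentiating gives
\begin{equation}\label{psi}
\psi'(a^{-1}-a)=\frac{a^{-1}+a}{a^{-2}+1}=a\in(0,1].
\end{equation}
If $0<|v|\le1$ and $y=x+(|v|^{-2}-1)v$, then $|y-x|=|v|^{-1}-|v|$ and
$F(x,v)=u(y)-\psi(|y-x|)$.  Every $y\in\R^n$ arises in this way, and $F$ is
continuous at $v=0$.  Therefore
$$
U(x)=\sup_{y\in\R^n}\big[u(y)-\psi(|y-x|)\big].
$$
By \eqref{psi}, this is a supremum of functions of $x$ with Lipschitz constant
at most $1$.

Taking $|p-x|=1$ in \eqref{U} shows that $U\ge u$, and taking $p=x$ shows that
$U\ge-\frac12$.  Let $x$ be a point at which $U$ has a second order Taylor
expansion.  If $U(x)=u(x)$, then $u(x)\ge-\frac12$ and $U-u$ has a minimum at
$x$, so (b) holds.  If $U(x)>u(x)$, then the maximum in \eqref{U} is attained
at some $p$ with $|p-x|<1$.  For this fixed $p$, the smooth function
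$$
z\mapsto u^p(z)+\tfrac12\big(|z-p|^2-1\big)
$$
is at most $U$ on $B(p,1)$ and equals $U$ at $x$.  Thus
$D^2U(x)\ge D^2u^p(x)+I$, and (a) follows from Lemma~\ref{kelvin}.
\end{proof}

\section{Potentials}\label{potentials}

In this section we construct the admissible functions to which
Proposition~\ref{envelope} will be applied.  They are built from the Newtonian
potential of a $j$-dimensional ball, slightly smoothed and regarded as a radial
function on $\R^n$.

\begin{lemma}\label{potential}
Let $G$ be the union of a finite nonempty family of balls $B(y_i,r_i)$ and let
$m>\sum r_i^j$.  There is a $j$-admissible function $u$ such that for every
$j$-plane $P$,
\begin{equation}\label{source}
\tr_PD^2u\ge\frac jm\,e^{(j-2)u}\qquad\text{on }G.
\end{equation}
\end{lemma}
\begin{proof}
Write $m=\lambda\sum r_i^j$, so that $\lambda>1$.  Choose a smooth
nondecreasing function $\mu$ on $[0,\infty)$ with $\mu(t)=t^j$ for $t\le1$ and
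$\mu(t)=\lambda$ for large $t$.  Set
$$
g(t)=t^{-j}\mu(t),\qquad h(t)=t^2g(t)+\int_t^\infty s^{2-j}\mu'(s)\,ds.
$$
Then $g(|x|)$ and $h(|x|)$ are smooth positive functions on $\R^n$.  We have
$g=1$ on $[0,1]$, $h=\lambda t^{2-j}$ for large $t$, and
\begin{equation}\label{h}
h\ge t^2g,\qquad h'=-(j-2)\,tg.
\end{equation}
With $t_i=|x-y_i|/r_i$, define
$$
Z_i=g(t_i)(x-y_i),\qquad N_i=r_i^2h(t_i),\qquad
Z=\sum_iZ_i,\qquad N=\sum_iN_i.
$$
By \eqref{h}, $\na N=-(j-2)Z$.  For large $|x|$ we have
$N=\lambda\sum r_i^j|x-y_i|^{2-j}$.

If $j>2$, set $u=-(j-2)^{-1}\log(N/m)$.  If $j=2$, then $N=m$ is constant.  In
this case each $Z_i$ is the gradient of a smooth function equal to
$\lambda r_i^2\log|x-y_i|$ for large $|x|$, and we let $u$ be the sum of these
functions divided by $m$.  In both cases,
$$
\na u=Z/N,\qquad N=me^{-(j-2)u}.
$$
Property (ii) follows from the expressions for large $|x|$, since
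$\lambda\sum r_i^j=m$ and
$$
|x-y_i|^2=|x|^2\big(1-2\langle\xi,y_i\rangle+|y_i|^2|\xi|^2\big),
\qquad \xi=x/|x|^2.
$$

Differentiating $\na u=Z/N$ gives
\begin{equation}\label{hess}
D^2u=\frac{DZ}{N}+(j-2)\frac{Z\otimes Z}{N^2},
\end{equation}
so that
\begin{equation}\label{trS}
\tr_PS[u]=\frac1N\Big(\dv_PZ-j\,\frac{|P^\perp Z|^2}{N}\Big).
\end{equation}
For $x\ne y_i$, let $\tau=|P(x-y_i)|^2/|x-y_i|^2\in[0,1]$.  With $g$, $h$ and
$\mu$ evaluated at $t=t_i$, we have
\begin{equation}\label{each}
\begin{split}
\dv_PZ_i&=jg+\tau tg'=j(1-\tau)g+\tau t^{1-j}\mu'\\
&\ge j(1-\tau)\frac{t^2g^2}{h}=j\,\frac{|P^\perp Z_i|^2}{N_i},
\end{split}
\end{equation}
where we used $\mu'\ge0$ and \eqref{h}.  The inequality between the outer terms
holds at $x=y_i$ by continuity.  The Cauchy--Schwarz inequality gives
$|P^\perp Z|^2\le N\sum_i|P^\perp Z_i|^2/N_i$.  So summing \eqref{each} shows
that \eqref{trS} is nonnegative, which is (i).

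Finally, each $\dv_PZ_i$ is nonnegative everywhere and equals $j$ on
$B(y_i,r_i)$.  Hence \eqref{hess} gives $\tr_PD^2u\ge j/N$ on $G$, which is
\eqref{source}.
\end{proof}

\begin{proposition}\label{field}
Suppose that a compact set $K\subset\R^n$ is covered by finitely many balls
$B(y_i,r_i)$, and let $R>c_j(\sum r_i^j)^{1/j}$.  There is a smooth function
$\phi$ on $\R^n$ with $|\na\phi|\le R$ such that for every $k\ge j$ and every
$k$-plane $Q$,
$$
\tr_QD^2\phi\ge0\quad\text{on }\R^n,\qquad\qquad
\tr_QD^2\phi\ge k\quad\text{on }K.
$$
\end{proposition}
\begin{proof}
The trace over $Q$ is $k/j$ times the average of the traces over the coordinate
$j$-planes of an orthonormal basis of $Q$.  So it suffices to treat $k=j$.  We
may assume that $K$ is nonempty.  Since the rescaling
$\phi\mapsto R^2\phi(\cdot/R)$ preserves bounds on the Hessian, we may also
assume that $R=1$.  The hypothesis then reads $\sum r_i^j<e^{-(j-2)/2}$.

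Let $u$ be given by Lemma~\ref{potential} with $m=e^{-(j-2)/2}$, and let $U$ be
its envelope.  At a point where alternative (b) of
Proposition~\ref{envelope} holds, \eqref{traces} gives
$\tr_PD^2U\ge\tr_PD^2u\ge0$ for every $j$-plane $P$.  If this point lies in
$G$, then \eqref{source} gives
$$
\tr_PD^2U\ge j\,e^{(j-2)(u+\frac12)}\ge j.
$$
Combining this with alternative (a), we see that $\tr_PD^2U\ge0$ almost
everywhere on $\R^n$ and $\tr_PD^2U\ge j$ almost everywhere on $G$.  Now $G$ is
an open neighborhood of $K$ and $|\na U|\le1$.  By \eqref{mollify},
$\phi=U_\eta$ has the required properties for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover}]
By inner regularity, it suffices to bound $\|V\|(K)$ for compact $K\subset E$.
Finitely many of the balls cover $K$.  Let $R>c_j(\sum r_i^j)^{1/j}$ and let
$\phi$ be as in Proposition~\ref{field}.  Given $\ep>0$, choose a smooth
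compactly supported $\chi$ with $0\le\chi\le1$, $|\na\chi|\le\ep$, and $\chi=1$
on $K$.  Then
$$
R\,|\de V|\ge\int\dv_Q(\chi\na\phi)\,dV
\ge k\,\|V\|(K)-\ep R\,\|V\|(\R^n).
$$
Let $\ep\to0$, and then let $R$ decrease to $c_j(\sum r_i^j)^{1/j}$.
\end{proof}

For varifolds carried by a rectifiable set, the covering can be replaced by
Hausdorff measure $\cH^k$.

\begin{corollary}\label{size}
Let $k\geq 2$.  If $V$ is a $k$-varifold and $\|V\|$ is concentrated on a
countably $k$-rectifiable Borel set $E$ with $\cH^k(E)<\infty$, then
$$
k\om_k^{1/k}\,\|V\|(\R^n)\le c_k\,\cH^k(E)^{1/k}\,|\de V|.
$$
In particular, every compact immersed $\Si^k\subset\R^n$ satisfies
$$
k\om_k^{1/k}\,|\Si|^{1-1/k}\le c_k\Big(|\pa\Si|+\int_\Si|H|\,da\Big).
$$
\end{corollary}
\begin{proof}
Hausdorff measure and spherical measure agree on such a set
(\cite[3.2.26]{F}).  So for each $\ep>0$ there is a covering of $E$ by open
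balls with $\om_k\sum r_i^k\le\cH^k(E)+\ep$.  Apply Theorem~\ref{cover} with
$j=k$.  For the second statement, take $E=f(\Si)$ and note that
$\cH^k(E)\le|\Si|$.
\end{proof}

\begin{remark}
If $\Si^k$ is a free boundary minimal submanifold of the unit ball, then
\eqref{firstvar} with $X=x$ gives $k|\Si|=|\pa\Si|$.  So
Theorem~\ref{cover} with $j=2$ says that every covering of $\Si$ by balls has
$\sum r_i^2\ge1$.  For $k=2$ this strengthens the area bound $|\Si|\ge\pi$ of
Fraser and Schoen \cite{FS}.
\end{remark}

\section{Diffused Surfaces}\label{diffused}

We now turn to the constant $\ga(k)$ in \eqref{MS}.  The function $M$ is the
same whether it is defined using open or closed balls.

\begin{proof}[Proof of Theorem~\ref{gamma}]
For $t>0$, the set $G_t=\{M>t\}$ is the union of the balls $B(y,r)$ for which
$\|V\|(B(y,r))>t\om_kr^k$.  Let $K\subset G_t$ be compact.  By the finite
Vitali covering lemma, there are pairwise disjoint such balls $B(y_i,r_i)$ with
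$K\subset\bigcup B(y_i,3r_i)$.  They lie in $G_t$, so
$$
t\om_k\sum_i r_i^k\le\|V\|(G_t).
$$
Theorem~\ref{cover} with $j=k$ therefore gives
$$
k\,\|V\|(K)\le3c_k\Big(\frac{\|V\|(G_t)}{t\om_k}\Big)^{1/k}|\de V|.
$$
Taking the supremum over $K$, we obtain
$$
\|V\|(G_t)^{1-1/k}\le\frac{3c_k}{k\om_k^{1/k}}\,t^{-1/k}\,|\de V|.
$$
Since $\{M\ge d\}\subset G_t$ for every $t<d$, it follows that
$k\om_k^{1/k}\ga(k)\le3c_k<3\sqrt e<5$.

For the lower bounds, let $D_r$ denote the open disk of radius $r$ about the
origin in $\R^k\subset\R^n$.  Fix $0<a<1$ and $0\le\ep<1$, and set
$\rho=(1+a)/2$.  Let $V$ be the varifold with tangent plane $\R^k$ and density
$$
(1-\ep)\,\mathbf 1_{D_1}+\ep\,(\rho/a)^k\,\mathbf 1_{D_a}.
$$
If $y\in\R^k$ and $|y|=1-\rho$, then $D_a\subset B(y,\rho)\cap\R^k\subset D_1$.
So $\|V\|(B(y,\rho))=\om_k\rho^k$.  These balls cover $D_1$, and hence $M\ge1$
on $D_1$.  Also,
$$
\|V\|(D_1)=\om_k\big(1-\ep+\ep\rho^k\big),\qquad
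|\de V|=k\om_k\big(1-\ep+\ep\rho^k/a\big).
$$
Thus \eqref{MS} with $d=1$ implies
\begin{equation}\label{lower}
k\om_k^{1/k}\ga(k)\ge\frac{(1-\ep+\ep\rho^k)^{1-1/k}}{1-\ep+\ep\rho^k/a}.
\end{equation}
The right-hand side equals $1$ at $\ep=0$.  When $a=\frac14$, its derivative at
$\ep=0$ is
$$
\frac1k\Big[1-(3k+1)\Big(\frac58\Big)^k\Big].
$$
This is positive for all $k\ge7$, because $22\cdot5^7<8^7$ and $(3k+1)(5/8)^k$
decreases for $k\ge2$.  So the first inequality of the theorem is strict for
$k\geq 7$.

Finally, fix $a$, take $k$ large, and choose $\ep$ so that $1-\ep=k\rho^k$.  The
right-hand side of \eqref{lower} is then at least
$$
\frac{(k\rho^k)^{1-1/k}}{(k+1/a)\rho^k}=\frac{k^{1-1/k}}{\rho\,(k+1/a)},
$$
which tends to $1/\rho=2/(1+a)$ as $k\to\infty$.  Letting $a\to0$ proves the
last assertion.
\end{proof}

\section{Dimension Two}\label{two}

In \S\ref{potentials} we made no use of the term $j|P^\perp\na u|^2$ in
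\eqref{traces}.  When $j=2$ it can be used to absorb the mean curvature.  This
gives a one-parameter family of inequalities, from which
Theorem~\ref{willmore} follows.

\begin{proposition}\label{family}
Let $f:\Si^2\to\R^n$ be an immersion of a compact surface.  If $0<s<1$, then
\begin{equation}\label{familyineq}
\frac{L}{\sqrt{4\pi A(1-s)}}+\frac{W}{4\pi s}\ge1.
\end{equation}
\end{proposition}
\begin{proof}
Both terms are invariant under dilations, so we may assume that $(1-s)A=\pi$.
We must then show that $2\pi\le L+W/(2s)$.  For $\ep>0$, set
\[
\begin{split}
u(x)&=\frac1{2A}\int_\Si\log\big(|x-f(q)|^2+\ep^2\big)\,da(q),\\
\theta^\ep(x)&=\frac1\pi\int_\Si
\frac{\ep^2}{\big(|x-f(q)|^2+\ep^2\big)^2}\,da(q).
\end{split}
\]
For every $2$-plane $P$, the function $w(z)=\frac12\log(|z|^2+\ep^2)$ satisfies
$$
\tr_PD^2w=\frac{2\ep^2}{(|z|^2+\ep^2)^2}+2|P^\perp\na w|^2.
$$
Averaging over $\Si$ and applying Jensen's inequality gives
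\begin{equation}\label{soft}
\tr_PD^2u\ge2(1-s)\theta^\ep+2|P^\perp\na u|^2.
\end{equation}
By \eqref{traces}, this implies (i) with $j=2$.  Property (ii) is checked as in
Lemma~\ref{potential}, with $y_i$ replaced by $f(q)$ and $|y_i|^2$ by
$|f(q)|^2+\ep^2$.  So $u$ is $2$-admissible.

Let $U$ be the envelope of $u$ and set $\beta=\min(\theta^\ep,1)$.  We claim that
almost everywhere, for every $2$-plane $P$,
$$
\tr_PD^2U\ge2(1-s)\beta+2s|P^\perp\na U|^2.
$$
In alternative (a) of Proposition~\ref{envelope}, this holds because
$\beta\le1$ and $|\na U|\le1$.  In alternative (b), it follows from
\eqref{soft}.  By \eqref{mollify} and Jensen's inequality, the smooth vector
field $X=\na U_\eta$ therefore satisfies $|X|\le1$ and
$$
\dv_PX\ge2(1-s)\beta_\eta+2s|P^\perp X|^2
$$
at every point and for every $2$-plane $P$.  Take $P=T\Si$.  Since $H$ is normal,
$$
-\langle X,H\rangle\le2s|P^\perp X|^2+\frac{|H|^2}{8s}.
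$$
Substitute these two inequalities into \eqref{firstvar} and cancel the terms
involving $P^\perp X$.  Since $\beta$ is continuous, we may let $\eta\to0$ to
obtain
\begin{equation}\label{almost}
2(1-s)\int_\Si\min(\theta^\ep\circ f,1)\,da\le L+\frac{W}{2s}.
\end{equation}

If $q$ is an interior point of $\Si$, choose coordinates centered at $q$ in which
$df_q$ is an isometry, and dilate them by $1/\ep$.  Fatou's lemma gives
$$
\liminf_{\ep\to0}\theta^\ep(f(q))\ge
\frac1\pi\int_{\R^2}\frac{d\zeta}{(1+|\zeta|^2)^2}=1.
$$
By dominated convergence, the left-hand side of \eqref{almost} tends to
$2(1-s)A=2\pi$ as $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{willmore}]
There is nothing to prove if $W\ge4\pi$.  If $W=0$, let $s\to0$ in
\eqref{familyineq}.  Otherwise take $s=(W/4\pi)^{1/2}$.  Then
\eqref{familyineq} becomes $L^2\ge4\pi A(1-s)^3$, which is
\eqref{willmoreineq}.
\end{proof}

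\end{document}
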